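\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\BP}{\mathbf P}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RU}{\mathrm U}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
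\newcommand{\sing}{\mathrm{SS}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of Fourier Coefficients over Function Fields]
{On the Growth of Fourier Coefficients of Siegel and Hermitian
Automorphic Forms over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F30, 11F46; Secondary 11F55, 11T23, 14F20}
\keywords{Fourier Coefficients of Automorphic Forms, Resnikoff--Salda\~na
Conjecture, Singular Support, Higgs Fields}

\begin{abstract}
The Resnikoff--Salda\~na conjecture on Fourier coefficients of Siegel cusp
forms of degree $n$ is false as stated, and it is an open problem to find the
exponent that should replace it. We treat the analogous problem for
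square-integrable automorphic functions over a function field with odd constant
field $\BF_q$, at indices whose successive minima are comparable. We prove that
all nonsingular coefficients save $\frac{n+1}{8}$ over Hecke's exponent on
$\Sp_{2n}$, and $\frac n4$ on $\RU(n,n)$, up to a factor $1-O(1/\log q)$. For
$\BF_q(t)$ and even $n$, in the limit of large $q$, the second saving is best
possible and the first is best possible to within $\frac18$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a Siegel cusp form of degree $n$ and weight $k$, with Fourier
coefficients $a(T)$. One says that $\delta$ is a {\sl saving} if
\begin{equation}\label{classical}
a(T)\ll_{f,\epsilon}(\det T)^{\frac k2-\delta+\epsilon}.
\end{equation}
Hecke's argument gives $\delta=0$. Resnikoff and Salda\~na (\cite{RS74})
conjectured $\delta=\frac{n+1}4$, which corresponds to the size of $a(T)$ in
mean square. For $n=1$ this is Deligne's theorem. In higher degree there are
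counterexamples, coming from theta series and from lifts (\cite{BR88},
\cite{Ko04}). Two questions are left:
\begin{enumerate}
\item Does a fixed proportion of the conjectured saving hold in all degrees?
\item If so, what is the best proportion?
\end{enumerate}

The published upper bounds are far from answering them. For general $n$ the
best saving is that of B\"ocherer and Kohnen (\cite{BK93}; see also
\cite{Br16}), which is less than $\frac1n$. For $n=2$, Kohnen (\cite{Ko93})
obtained $\frac{13}{36}$, and the recent preprint \cite{P26} obtains
$\frac5{12}$. Over function fields, Altu\u g and Tsimerman (\cite{AT14})
settled the corresponding problem for half-integral weight in degree one. We
know of no published result of comparable strength in general degree.

In this paper we take up both questions over the function field $F$ of a curve
over $\BF_q$, with $q$ odd, for $G=\Sp_{2n}$ and $G=\RU(n,n)$. Let $d$ be the
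dimension of the unipotent radical of the Siegel parabolic subgroup, so that
$d=\frac{n(n+1)}2$ or $d=n^2$. For an idele $z$ put
$m(z)=\diag(z1_n,z^{-1}1_n)$. We prove (Theorem \ref{main}) that every
square-integrable automorphic function $\varphi$ of fixed level, in particular
every cusp form, satisfies
\begin{equation}\label{intro}
\varphi_T(m(z))\ll |z|^{\frac d2(1-\frac{c}{\log q})}\,\|\varphi\|_2
\qquad(|z|\le 1),
\end{equation}
uniformly in all nonsingular $T$. Here $c$ is an absolute constant. No condition
is imposed on the content or the discriminant of $T$.

To compare with \eqref{classical}, suppose that the successive minima of a
reduced positive definite $T$ are all of size $|z|^{-2}$. Then
$\det T\asymp|z|^{-2n}$, and $\varphi_T(m(z))$ has the size of
$a(T)(\det T)^{-k/2}$. Thus the conjectured saving corresponds to $|z|^d$, and
for large $q$ the estimate \eqref{intro} gives one half of it, namely
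$$
\delta=\frac{n+1}8\quad\text{for }\Sp_{2n},\qquad
\delta=\frac n4\quad\text{for }\RU(n,n).
$$
For $n=1$ this is the exponent $\frac14$ that comes from Weil's bound for
Kloosterman sums. In higher degree the proportion one half is the true one. We
show (Theorem \ref{sharp}) that for $F=\BF_q(t)$ and $n$ even, the saving for
square-integrable functions cannot exceed $\frac{n+2}8$ and $\frac n4$
respectively, up to $O(1/\log q)$.

These results have the following limits. They say nothing about number fields,
where (1) and (2) are not settled here. The estimate \eqref{intro} is
nontrivial only when $q$ exceeds an absolute constant. For $T$ with very unequal
successive minima, Theorem \ref{main} loses a power of their ratio. Finally, we
do not claim that the functions which show optimality are cuspidal.

The proof writes $\varphi_T$ in terms of exponential sums in a number of
variables that grows like $\log|z|^{-1}$, and bounds their cohomology by means
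of Beilinson's singular support (\cite{B16}). The closest earlier work is that
of Sawin. He bounded stalks of perverse sheaves by the fibers of their
characteristic cycles (\cite{S21}) and applied this to sup-norms of automorphic
forms (\cite{S19}). His method also has a loss that disappears as
$q\to\infty$. The use of the Radon transform to control a Fourier transform is
due to Brylinski (\cite{Bry86}). That geometric Whittaker coefficients are
governed by Higgs fields in a Kostant slice is an idea of F\ae rgeman--Raskin
(\cite{FR22}) and Nadler--Taylor (\cite{NT22}), and coefficients attached to
other nilpotent orbits are studied by Lysenko (\cite{L22}).

We use no Hecke eigensheaves, only the fact that a sheaf pulled back from the
stack of $G$-bundles has Higgs fields as its singular covectors. The main new
step is a bound for the dimension of the space of bundles that carry a Higgs
field with lower left block $T$. It is obtained by degenerating this space,
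whatever the arithmetic of $T$, to a jet scheme of the variety of square-zero
matrices. These jet schemes have at most half the ambient dimension, and this is
the origin of the proportion one half.

Section 2 contains the precise statements and the results that we quote. The
dimension bound is proved in Section 3 and is turned into a vanishing theorem in
Section 4. The upper bound is completed in Section 5, and the lower bound is
proved in Section 6.

\section{Fourier Coefficients and Bundles}

\subsection{Fourier coefficients along the Siegel parabolic subgroup}
Let $\BF=\BF_q$ have odd characteristic $p$. Let $X$ be a smooth projective
geometrically connected curve over $\BF$, of genus $g_X$, with canonical bundle
$\omega$, function field $F$ and ring of adeles $\BA$. For a divisor $D$, let
$\CO(D)\subset\BA$ be the set of adeles with poles bounded by $D$, and put
$\CO=\CO(0)$.

Let $\BF'$ be either $\BF$ (the {\sl symplectic case}) or its quadratic
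extension (the {\sl unitary case}). Consider the $\BF$-algebra
$R=\Mat_n(\BF')$ with the involution $x^*={}^t\ol x$. For a commutative
$\BF$-algebra $C$ put
\begin{align*}
J(C)&=\{x\in R\otimes C\mid x^*=x\},\\
G(C)&=\{g\in\GL_2(R\otimes C)\mid g^*wg=w\},\qquad
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{align*}
Then $G$ is $\Sp_{2n}$ or $\RU(n,n)$, and $d=\dim J$ is $\frac{n(n+1)}2$ or
$n^2$. The Siegel parabolic subgroup $P=MU$ is given by
$$
m(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix}\in M,\qquad
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\in U\quad(x\in J).
$$

Fix a nontrivial additive character $\psi$ of $\BF$. For
$T\in J(\BF)\otimes\Omega^1_{F}$ and $x\in J(\BA)$ put
$\langle T,x\rangle=\sum_v\Res_v\tr(Tx)\in\BF$, the residues being traced down
to $\BF$. We call $T$ {\sl nonsingular} if $\det T\neq0$. The $T$-th Fourier
coefficient of a smooth function $\varphi$ on $G(F)\bs G(\BA)$ is
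$$
\varphi_T(g)=\int_{J(F)\bs J(\BA)}\varphi(u(x)g)\,\psi(-\langle T,x\rangle)\,dx,
$$
with $dx$ of total mass one. For an effective divisor $N$, let
$K(N)\subset G(\CO)$ be the principal congruence subgroup, and let $L^2(N)$ be
the space of right $K(N)$-invariant functions in $L^2(G(F)\bs G(\BA))$. We give
$G(\CO)$ volume one. For $g\in G(\BA)$, let $h(g)$ be the least degree of an
effective divisor that bounds the poles of the entries of $g$. Note that
$g^{-1}=w^{-1}g^*w$ has the same poles as $g$.

\begin{prob}\label{problem}
Find the supremum of the exponents $\rho$ such that, for every $N$ and every
$\varphi\in L^2(N)$, one has $\varphi_T(m(z))\ll_\varphi|z|^\rho$ uniformly in
all nonsingular $T$ and all $z\in\BA^\times$ with $|z|\le1$.
\end{prob}

The saving that corresponds to $\rho$ is $\delta=\rho/2n$. Our two results on
Problem \ref{problem} are as follows.

\begin{thm}\label{main}
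There are an absolute constant $c$ and a constant $c'=c'(F,G)$ with the
following property. Let $N\neq0$ be an effective divisor and
$\varphi\in L^2(N)$. Then
$$
|\varphi_T(m(z)g)|\le q^{c'(\deg N+h(g))}\,
|z|^{\frac d2(1-\frac c{\log q})}\,\|\varphi\|_2
$$
for all nonsingular $T$, all $g\in G(\BA)$ and all $z\in\BA^\times$ with
$|z|\le1$.
\end{thm}

\begin{thm}\label{sharp}
Assume that $F=\BF_q(t)$, that $n$ is even, and that $q>n$. Put
$$
\rho_0=\begin{cases}\frac d2+\frac n4&\text{in the symplectic case},\\[2pt]
\frac d2&\text{in the unitary case}.\end{cases}
$$
Then there are $\varphi\in L^2(0)$, nonsingular $T_e$ and ideles $z_e$ with
$|z_e|=q^{-e}$, such that
$$
\limsup_{e\to\infty}\
|\varphi_{T_e}(m(z_e))|\cdot|z_e|^{-\rho_0-\frac1{\log q}}=\infty.
$$
\end{thm}

\subsection{Results from \'etale cohomology}\label{etale}
Fix a prime $\ell\equiv1\pmod p$. Then $\psi$ defines an Artin--Schreier sheaf
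$\CL_\psi$ with coefficients in $\BZ_\ell$, $\BQ_\ell$ or $\Lambda=\BZ/\ell$. A
{\sl complex} will mean a bounded constructible complex of $\Lambda$-sheaves on
a variety over $\ol\BF$. We write $\CK\in D^{\le a}$ if the support of
$\CH^i(\CK)$ has dimension at most $a-i$ for every $i$.

\begin{thm}[Theorems 1.3, 1.4 and Lemmas 1.2, 2.1, 2.2, \cite{B16}]\label{SS}
Every complex $\CK$ on a smooth variety $Y$ has a singular support
$\sing(\CK)$, a closed conical subset of $T^*Y$, with the following properties.
All varieties below are smooth.
\begin{enumerate}
\item If $f:Y\to\Aff^j$ is such that $df_y^*(\xi)\notin\sing(\CK)_y$ for all
covectors $\xi\ne0$, then $f$ is locally acyclic relative to $\CK$ near $y$.
\item If $f:Y'\to Y$ is smooth, then $\sing(f^*\CK)$ is the pullback of
$\sing(\CK)$.
\item If $f:Y\to Y'$ is proper and $\xi\in\sing(f_*\CK)_{y'}$, then
$df_y^*(\xi)\in\sing(\CK)_y$ for some $y\in f^{-1}(y')$.
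\item In a distinguished triangle, the singular support of each term lies in the
union of those of the other two.
\end{enumerate}
\end{thm}

The next lemma is essentially \cite[Corollary 1.5]{S21}. We include a proof of
the version that we need.

\begin{lem}\label{stalk}
Let $Y$ be smooth and connected, $\CK\in D^{\le a}$ a complex on $Y$, and $y$ a
closed point. Then $\CH^i(\CK)_y=0$ for $i>a-\dim Y+\dim\sing(\CK)_y$.
\end{lem}

\begin{proof}
We may assume that $y$ lies in the closed support of $\CK$, so that
$0\in\sing(\CK)_y$. Put $j=\dim Y-\dim\sing(\CK)_y$. A general $j$-dimensional
subspace of $T_y^*Y$ meets the cone $\sing(\CK)_y$ only in $0$. Choose functions
near $y$ whose differentials form a basis of this subspace. They define a map
$f$ to $\Aff^j$ which is locally acyclic near $y$. Hence $\CK_y$ is the
cohomology of the Milnor fiber of $f$ at $y$ over a geometric generic point
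$\ol\eta$. This fiber is a filtered limit of affine schemes \'etale over
$Y_{\ol\eta}$, and the restriction of $\CK$ to $Y_{\ol\eta}$ lies in
$D^{\le a-j}$. By Artin's vanishing theorem (\cite[Expos\'e XIV]{SGA4}), there
is no cohomology in degrees greater than $a-j$.
\end{proof}

We also use the following three standard results.

\begin{thm}[Sections 2.1 and 2.4, \cite{KL85}]\label{FT}
Let $S$ be a variety, $W$ a vector space, and $\CK\in D^{\le a}$ a complex on
$S\times W$. Then the unshifted Fourier transform
$\mathrm{pr}_{2!}(\mathrm{pr}_1^*\CK\otimes\CL_\psi(\langle\ ,\ \rangle))$ on
$S\times W^*$ lies in $D^{\le a+\dim W}$.
\end{thm}

\begin{thm}[Th\'eor\`eme 3.3.1, \cite{D80}]\label{deligne}
If $f$ is a function on a separated scheme $Y$ of finite type over $\BF$, then
the eigenvalues of Frobenius on $H^i_c(Y_{\ol\BF},\CL_\psi(f))$, with
$\BQ_\ell$-coefficients, have absolute value at most $q^{i/2}$.
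\end{thm}

\begin{thm}[a special case of Theorem 12, \cite{Ka01}]\label{katz}
There is an absolute constant $C_0$ with the following property. If
$Y\subset\Aff^a$ is defined by $a'$ equations of degree at most $2$, and $f$ is
a polynomial of degree at most $2$, then
$\sum_i\dim_{\BQ_\ell}H^i_c(Y_{\ol\BF},\CL_\psi(f))\le C_0^{a+a'}$.
\end{thm}

\subsection{Bundles with level structure}\label{bundles}
If $D$ bounds the poles of $g$, then the right translate by $g$ of a function in
$L^2(N)$ lies in $L^2(N+2D)$. So it suffices to prove Theorem \ref{main} for
$g=1$. Put
$$
\nu=\deg N\ge1,\qquad |z|=q^{-e}.
$$

\textbf{Convention.} {\it Implied constants depend only on $F$ and $G$. In
particular they do not depend on $N$, $z$, $T$ or $\varphi$.}

\smallskip
Fix a place $v_0$ with uniformizer $\varpi$. Since
$\varphi_T(m(az))=\varphi_{a^2T}(m(z))$ for $a\in F^\times$, we may assume that
$z$ is the product of a power of $\varpi$ and an element of a fixed compact set.
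Then $h(m(z))\le e+O(1)$. Let $L$ be the line bundle of degree $-e$ defined by
the lattice $z\CO$.

A class $b\in G(F)\bs G(\BA)/K(N)$ defines a $G$-bundle on $X$ with a
trivialization over $N$. The isomorphisms from the object defined by $g$ to the
one defined by $g'$ are the elements $\gamma\in G(F)$ with
$(g')^{-1}\gamma g\in K(N)$. Let $\Gamma_b$ be the finite automorphism group of
$b$, and let $\alpha_b$ be the dimension of its automorphism group scheme.

Denote by $V_x$ the object defined by $u(x)m(z)$. Up to isomorphism it depends
only on the image of $x\in J(\BA)$ in
$$
E=J(\BF)\otimes\bigl(\BA/(F+z^2\CO(-N))\bigr)=J(\BF)\otimes H^1(X,L^2(-N)).
$$
By Riemann--Roch and Serre duality,
$$
\dim E=2de+O(\nu),\qquad E^*=J(\BF)\otimes H^0(X,L^{-2}\omega(N)).
$$
The coefficient $\varphi_T(m(z))$ vanishes unless $T\in E^*$, and in that case
\begin{equation}\label{finite}
\varphi_T(m(z))=\frac1{|E|}\sum_{x\in E}\varphi(V_x)\,\psi(-\langle T,x\rangle).
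\end{equation}
Let $\CS$ be the set of classes of the $V_x$.

\begin{lem}\label{classes}
One has $|\CS|\le(e+1)^nq^{O(\nu)}$. Each $b\in\CS$ has a representative $g_b$
with $h(g_b)\le e+O(1)$, and satisfies $\alpha_b\le2de+O(1)$ and
$|\Gamma_b|\le q^{O(e+1)}$.
\end{lem}

\begin{proof}
By reduction theory (\cite{H69}), there is a compact set $\Omega$ such that
every element of $G(\BA)$ lies in
$G(F)\,m(\diag(\varpi^{\lambda_1},\dots,\varpi^{\lambda_n}))\,\Omega$ for some
$\lambda\in\BZ^n$. The associated vector bundle of rank $2n$ on $X_{\BF'}$ then
has, for each $i$, a line subsheaf of degree at least
$|\lambda_i|\deg v_0-O(1)$. The vector bundle of $V_x$ is an extension of
$(L^{-1})^{\oplus n}$ by $L^{\oplus n}$, so its line subsheaves have degree at
most $e$. Hence $|\lambda_i|\deg v_0\le e+O(1)$ for the classes in $\CS$. Since
$\Omega$ meets $q^{O(\nu)}$ cosets of $K(N)$, the first two claims follow.

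The bundle $\ad V_x$ has a filtration with quotients $J\otimes L^2$,
$R\otimes\CO_X$ and $J\otimes L^{-2}$. So
$\alpha_b\le h^0(\ad V_x)\le2de+O(1)$. In the same way the vector bundle of
$V_x$ has $q^{O(e+1)}$ endomorphisms.
\end{proof}

We have
\begin{equation}\label{norm}
\sum_b\frac{|\varphi(b)|^2}{|\Gamma_b|}=[G(\CO):K(N)]\,\|\varphi\|_2^2
\le q^{O(\nu)}\|\varphi\|_2^2 .
\end{equation}
If $e\le\nu+2g_X$, then \eqref{finite}, \eqref{norm} and Lemma \ref{classes}
already give Theorem \ref{main}. So in Sections 3--5 we assume that
$e>\nu+2g_X$, and we fix a nonsingular $T\in E^*$.

\section{On Higgs Fields with a Prescribed Corner}

In this section and the next we work over $\ol\BF$, and we keep the notation
$X$, $R$, $J$, $E$ for the base changes. The Lie algebra of $G$ consists of the
matrices
$$
\begin{pmatrix}A&B\\C&-A^*\end{pmatrix},\qquad A\in R,\quad B,C\in J,
$$
and the trace form identifies it with its dual. A {\sl Higgs field} on $V_x$ is
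a global section of $\ad V_x\otimes\omega(N)$. Its {\sl corner} is its lower
left block, which is an element of $E^*$. Let $Z_T\subset E$ be the Zariski
closure of the set of $x$ such that $V_x$ has a Higgs field with corner $T$.
Clearly $0\in Z_T$.

\subsection{Jets of square-zero matrices}

\begin{lem}\label{jets}
Let $T_0\in J(\ol\BF)$ be invertible and let $C=\ol\BF[s]/(s^r)$. Then the
variety $Y=\{y\in J(C)\mid yT_0y=0\}$ has dimension at most $dr/2$.
\end{lem}

\begin{proof}
In the symplectic case $J(C)$ consists of the symmetric matrices, and we let
$\Sigma=\{(i,j)\mid 1\le i\le j\le n\}$. In the unitary case
$R=\Mat_n\times\Mat_n$, the first projection identifies $J(C)$ with $\Mat_n(C)$,
and we let $\Sigma$ be the set of all pairs $(i,j)$. In both cases $\Sigma$
indexes the independent entries, and $|\Sigma|=d$.

The group $H=(R\otimes C)^\times$ acts on $J(C)$ by $y\mapsto gyg^*$. By the
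diagonalization of quadratic forms, or by the theory of elementary divisors,
every orbit is the orbit $O_a$ of a matrix
$s^a=\diag(s^{a_1},\dots,s^{a_n})$ with $0\le a_i\le r$. We bound $Y\cap O_a$
for each $a$.

If $\xi s^a+s^a\xi^*=0$ and $1\pm\xi$ are invertible, then
$(1+\xi)^{-1}(1-\xi)$ fixes $s^a$. This Cayley transform is injective, as $p$ is
odd. Hence $\dim O_a$ is at most the rank of the linear map
$\xi\mapsto\xi s^a+s^a\xi^*$. It follows that the codimension of $O_a$ in $J(C)$
is at least $\sum_\Sigma\min(a_i,a_j)$.

The element $gs^ag^*$ lies in $Y$ if and only if $s^a(g^*T_0g)s^a=0$. This says
that $g^*T_0g$ lies in a linear subspace of codimension
$\sum_\Sigma(r-a_i-a_j)_+$, where $x_+=\max(x,0)$. The map $g\mapsto g^*T_0g$ is
an orbit map onto the open set of invertible elements of $J(C)$, so all its
fibers have the same dimension. The same is true of $H\to O_a$. Therefore the
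codimension of $Y\cap O_a$ in $J(C)$ is at least
\begin{equation}\label{codim}
\sum_{(i,j)\in\Sigma}\bigl(\min(a_i,a_j)+(r-a_i-a_j)_+\bigr).
\end{equation}

Put $b_i=a_i-\frac r2$, and let $\chi_i$ be the indicator function of the
interval $[0,|b_i|]$ multiplied by the sign of $b_i$. The $(i,j)$-th term of
\eqref{codim} equals
$$
\frac r2+\frac{|b_i+b_j|-|b_i-b_j|}2=\frac r2+\int_0^\infty\chi_i\chi_j .
$$
The sum $\sum_\Sigma\chi_i\chi_j$ is $(\sum\chi_i)^2$ in the unitary case, and
$\frac12(\sum\chi_i)^2+\frac12\sum\chi_i^2$ in the symplectic case. It is
nonnegative in both. Hence \eqref{codim} is at least $dr/2$, while
$\dim J(C)=dr$.
\end{proof}

\subsection{Degeneration to jets}

\begin{prop}\label{dimZ}
One has $\dim Z_T\le de+O(\nu)$.
\end{prop}

\begin{proof}
Choose a point $o\in X(\ol\BF)$, outside the supports of $N$ and of the divisor
of $z$, at which $T$ is invertible. Let $t$ be a local parameter at $o$. Using
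$dt$ to trivialize $\omega$, write $T=\sum_{b\ge0}T_bt^b$ with $T_0$ invertible.
Put
$$
r=2e-\nu-2g_X\ge2,\qquad r'=2e+\nu+2g_X .
$$
Riemann--Roch gives the following two facts. First, $H^1(L^2(-N+r'o))=0$, so
every class in $E$ is represented by an adele supported at $o$ of the form
$$
x=\sum_{a=1}^{r'}x_at^{-a},\qquad x_a\in J.
$$
Secondly, for $0\le j<r$ there is a section $\sigma_j\in H^0(L^{-2}(-N))$ whose
expansion at $o$ has leading term $t^j$.

\smallskip
{\bf Step 1: the equations.} A Higgs field on $V_x$ with corner $T$ is a matrix
$\Phi=\left(\begin{smallmatrix}A&B\\T&-A^*\end{smallmatrix}\right)$, with $A$ a
section of $R\otimes\omega(N)$ and $B$ a section of $J\otimes L^2\omega(N)$ over
$X\setminus\{o\}$, such that
$$
u(-x)\Phi u(x)=
\begin{pmatrix}A'&B+xTx+A'x+x(A')^*\\T&-(A')^*\end{pmatrix},\qquad A'=A-xT,
$$
is regular at $o$. The entries of $\sigma_jB$ are differentials with no pole
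outside $o$, so their residues at $o$ vanish. Hence
\begin{equation}\label{quadrics}
\Res_o\ \sigma_j\bigl(xTx+A'x+x(A')^*\bigr)\,dt=0\qquad(0\le j<r).
\end{equation}

Let $W$ be the vector space of pairs $(x,A)$ as above for which $A'$ is regular
at $o$. The equations \eqref{quadrics} are homogeneous quadratic equations on
$W$. They define a cone $\wt Z\subset W$, and $\dim Z_T\le\dim\wt Z$.

\smallskip
{\bf Step 2: a linear section.} Since $H^1(\omega(N))=0$, the projection
$W\to J^{r'}$ is surjective. Its kernel $R\otimes H^0(\omega(N))$ has dimension
$O(\nu)$. Choose a linear splitting, and let $W'\cong J^r$ be the image under it
of the subspace where $x_a=0$ for $a>r$. Then $W'$ has codimension $O(\nu)$.
Every irreducible component of $\wt Z$ passes through $0$, so
$$
\dim\wt Z\le\dim(\wt Z\cap W')+O(\nu).
$$
On $W'$ we have $A'=\sum_{b\ge0}\sum_{a=1}^rA'_{b,a}(x_a)t^b$, with linear maps
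$A'_{b,a}$.

\smallskip
{\bf Step 3: the degeneration.} Give the coordinates of $x_a$ the weight $a$,
and consider the $j$-th equation in \eqref{quadrics}. A monomial $t^i$ of
$\sigma_j$ has $i\ge j$. Together with it, the term $x_aT_bx_{a'}$ contributes
to the residue only when $a+a'=i+b+1$. So it has weight at least $j+1$, with
equality only for $i=j$ and $b=0$. The term $A'_{b,a}(x_a)x_{a'}$ and its
adjoint contribute only when $a'=i+b+1$, so they have weight $a+a'\ge j+2$.

Substitute $\epsilon^ax_a$ for $x_a$, and divide the $j$-th equation by
$\epsilon^{j+1}$. This gives a family of cones in $J^r$ over the
$\epsilon$-line. Its fibers at $\epsilon\ne0$ are isomorphic to $\wt Z\cap W'$,
and its fiber $Z_0$ at $\epsilon=0$ is defined by
$$
\sum_{a+a'=i}x_aT_0x_{a'}=0\qquad(2\le i\le r).
$$
By upper semicontinuity of the fiber dimension in the projectivized family,
$\dim(\wt Z\cap W')\le\dim Z_0$.

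Put $y=\sum_{a=1}^{r-1}x_as^{a-1}$. The equations of $Z_0$ say that
$yT_0y\equiv0\pmod{s^{r-1}}$, and they do not involve $x_r$. Lemma \ref{jets}
gives $\dim Z_0\le\frac{d(r-1)}2+d\le de+O(1)$, and the proposition follows.
\end{proof}

\section{On Vanishing of Cohomology}

Fix $b\in\CS$, and regard $E$ as an affine space. Let $U_b$ be the scheme of
pairs $(x,\iota)$, where $x\in E$ and $\iota:V_x\to b$ is an isomorphism of
$G$-bundles with level structure. It is affine, of finite type, and defined over
$\BF$. For $a\in\BF$ consider the function
$$
f_a(x,\iota,\lambda)=\lambda(\langle T,x\rangle+a)
\quad\text{on }U_b\times\Gm .
$$

\begin{prop}\label{vanishing}
There is an integer $i_0\le3de+\alpha_b+O(\nu)$ such that, with
$\BQ_\ell$-coefficients,
$$
H^i_c\bigl((U_b\times\Gm)_{\ol\BF},\CL_\psi(f_a)\bigr)=0\qquad(i>i_0).
$$
\end{prop}

The proof occupies the rest of this section. The cohomology with
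$\BZ_\ell$-coefficients is computed by a perfect complex. By Nakayama's lemma it
is enough to prove the vanishing with coefficients in $\Lambda$.

\subsection{A smooth family}
For $H=G,P,M$, let $\Bun_{H,N}$ be the smooth stack of $H$-bundles on $X$
trivialized over $N$. Put $\CB=\Bun_{G,N}$. It has affine diagonal and pure
dimension $\beta=(g_X-1+\nu)\dim G\ge0$. The map $E\to\CB$ need not be smooth,
so we let the $M$-bundle vary.

Take a fixed smooth chart of the stack of $M$-bundles through the trivial
bundle, add trivializations over $N$, and twist by the central element $m(z)$.
This gives a smooth map $S\to\Bun_{M,N}$, with $S$ a smooth variety of dimension
$O(\nu)$, and a point $s_0\in S$ that maps to the bundle defined by $m(z)$. Put
$$
\CE=S\times_{\Bun_{M,N}}\Bun_{P,N}.
$$
At $s_0$, the vector bundles associated with $\mathrm{Lie}\,U$ and
$\mathrm{Lie}\,G/\mathrm{Lie}\,P$ are $J\otimes L^2$ and $J\otimes L^{-2}$, and
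$$
H^0(J\otimes L^2(-N))=0,\qquad H^1(J\otimes L^{-2}(-N))=0 .
$$
Replace $S$ by a connected neighborhood of $s_0$ on which both vanishings
persist. By the first, $\CE$ is a vector bundle over $S$ with fiber $E$ at
$s_0$. Shrinking $S$ again, we identify $\CE$ with $S\times E$. The second says
that there is no obstruction to deforming a $P$-reduction along with the
$G$-bundle. Hence the natural map
$$
f:\CE\longrightarrow\CB
$$
is smooth.

Conjugation by $\diag(\lambda1_n,1_n)$ is an action of $\Gm$ on $G$ by
automorphisms. It fixes $M$ and sends $u(x)$ to $u(\lambda x)$. It induces an
action of $\Gm$ on $\CB$, for which $f(s,\lambda x)=\lambda\cdot f(s,x)$.

Let $\CU$ be the fiber product of $f$ with the point $b$ of $\CB$. It is smooth
of dimension $\dim\CE-\beta$, and its fiber over $s_0$ is $U_b$. Put
$E_1=E\times\Aff^1$, and define
$$
\pi:\CU\times\Gm\to S\times E_1,\qquad
(s,x,\iota,\lambda)\mapsto(s,\lambda x,\lambda),\qquad \CK=\pi_!\Lambda .
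$$
Every nonempty fiber of $\pi$ has dimension $\alpha_b$. So $\CK$ lives in
degrees at most $2\alpha_b$, and its support has dimension at most
$\dim\CU+1-\alpha_b$. Thus
\begin{equation}\label{amplitude}
\CK\in D^{\le\dim S+\dim E_1-\beta+\alpha_b}.
\end{equation}

\begin{lem}\label{higgs}
If $\sing(\CK)$ contains a covector at $(s_0,x,\lambda)$ whose $E^*$-component
is $T$, then $x\in Z_T$.
\end{lem}

\begin{proof}
By the equivariance of $f$, the map $\pi$ is the base change under
$f\times\mathrm{id}$ of
$$
\Gm\to\CB\times\Aff^1,\qquad\lambda\mapsto(\lambda\cdot b,\lambda).
$$
Choose a smooth map $B\to\CB$ from a variety whose image contains $f(\CE)$, and
put $B'=\CE\times_\CB B$. The projection $B'\to\CE$ is smooth and surjective,
and $B'\to B$ is smooth. By base change, the pullback of $\CK$ to
$B'\times\Aff^1$ is the pullback of a complex on $B\times\Aff^1$. By Theorem
\ref{SS}(2), applied to both projections, the pullback of our covector to
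$B'\times\Aff^1$ kills the tangent spaces to the fibers of $B'\to B$.

A tangent vector of $\CE$ at $(s_0,x)$ lifts to such a tangent space when it
lies in the kernel of the Kodaira--Spencer map
$$
T_{(s_0,x)}\CE\longrightarrow H^1(X,\ad V_x(-N)).
$$
Hence the $\CE$-component of the covector factors through this map. By Serre
duality it is given by a Higgs field $\Phi$ on $V_x$. On the subspace $E$ of
vertical vectors, the Kodaira--Spencer map is induced by the inclusion
$J\otimes L^2\to\ad V_x$ of the upper right block. Its transpose sends $\Phi$ to
its corner. So the corner of $\Phi$ is $T$.
\end{proof}

Lemma \ref{higgs} includes the points with $\lambda=0$. It therefore controls
the singular support at infinity in $E$, which is the reason for introducing
$\lambda$.

\subsection{The Fourier transform}
Let $\CG$ be the unshifted Fourier transform of $\CK$, a complex on
$Y=S\times E_1^*$. Put $y=(s_0,T,a)\in Y$. By proper base change,
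\begin{equation}\label{stalkG}
\CH^i(\CG)_y=H^i_c(U_b\times\Gm,\CL_\psi(f_a)).
\end{equation}

\begin{lem}\label{ssG}
The fiber $\sing(\CG)_y\subset T^*_{s_0}S\times E_1$ is contained in
$T^*_{s_0}S\times Z_T\times\Aff^1$.
\end{lem}

\begin{proof}
We work on $Y^0=S\times(E_1^*\setminus\{0\})$, which contains $y$. Let $\BP$ be
the space of lines in $E_1$. Let $\ol\CK$ be the direct image with compact
supports of $\Lambda$ under
$$
\CU\to S\times\BP,\qquad(s,x,\iota)\mapsto(s,[x:1]).
$$
Away from the zero section, $\CK$ is the pullback of $\ol\CK$. Let
$\CI\subset\BP\times Y^0$ be the incidence variety. The projection
$p_1:\CI\to S\times\BP$ is smooth and $p_2:\CI\to Y^0$ is proper. Put
$\CR=p_{2*}p_1^*\ol\CK$.

In the definition of $\CG$, integrate first over $\lambda\in\Gm$, and compare
with the integrals over $\Aff^1$ and over $\{0\}$. This gives a distinguished
triangle
$$
\CG\longrightarrow\CR(-1)[-2]\longrightarrow\CP\longrightarrow\CG[1]
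$$
on $Y^0$, in which $\CP$ is a pullback from $S$. The covectors in $\sing(\CP)$
have $E_1$-component zero. By Theorem \ref{SS}(4), it remains to treat $\CR$.

Let $(\sigma,v)\in\sing(\CR)_y$ with $0\neq v\in E_1$. By Theorem
\ref{SS}(2) and (3), there are a point $([v_0],y)\in\CI$ and a covector in
$\sing(\ol\CK)$ at $(s_0,[v_0])$ that has the same pullback to $\CI$ as
$(\sigma,v)$. Pull this covector back to $(\sigma',\xi)\in\sing(\CK)$ at
$(s_0,v_0)$. The difference of the two covectors is conormal to the incidence
hypersurface. So it is a multiple $\mu$ of the differential of the pairing
$E_1\times E_1^*\to\Aff^1$, which means that
$$
v=\mu v_0,\qquad\xi=-\mu\,(T,a).
$$
In particular $\mu\neq0$, and we may take $v_0=v$ and $\mu=1$. Since
$\sing(\CK)$ is conical, it contains a covector at $(s_0,v)$ whose
$E^*$-component is $T$. By Lemma \ref{higgs}, $v\in Z_T\times\Aff^1$.
\end{proof}

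\begin{proof}[Proof of Proposition \ref{vanishing}]
By \eqref{amplitude} and Theorem \ref{FT},
$$
\CG\in D^{\le\dim Y+\dim E_1-\beta+\alpha_b}.
$$
By Lemma \ref{ssG} and Proposition \ref{dimZ},
$\dim\sing(\CG)_y\le de+O(\nu)$. Lemma \ref{stalk} shows that \eqref{stalkG}
vanishes in degrees greater than
$$
\dim E_1-\beta+\alpha_b+de+O(\nu)\le 3de+\alpha_b+O(\nu).\qedhere
$$
\end{proof}

\section{On the Upper Bound}

We return to the ground field $\BF$. For $b\in\CS$ put
$$
W(b)=\sum_{(x,\iota)\in U_b(\BF)}\psi(-\langle T,x\rangle).
$$

\begin{prop}\label{sum}
There is an absolute constant $C_1$ such that
$$
|W(b)|\le C_1^{de}\,q^{\frac{3de+\alpha_b}2+O(\nu)}.
$$
\end{prop}

\begin{proof}
For $a\in\BF$, let $W_a$ be the sum of $\psi(f_a)$ over $(U_b\times\Gm)(\BF)$.
Summing over $\lambda$ gives
$$
W_a=q\cdot\#\{(x,\iota)\mid\langle T,x\rangle=-a\}-|U_b(\BF)|.
$$
So $\sum_a\psi(a)W_a=qW(b)$, and it suffices to bound each $W_a$.

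We first describe $U_b$ by few equations. Fix an effective divisor $D_0$ with
$\BA=F+\CO(D_0)$, and a subspace $\wt E\subset J(\BF)\otimes\CO(D_0)$ that maps
isomorphically onto $E$. The points of $U_b(\BF)$ correspond to the pairs
$(x,\gamma)\in\wt E\times\Mat_2(R\otimes F)$ such that
\begin{equation}\label{model}
\gamma^*w\gamma=w,\qquad
g_b^{-1}\gamma\,u(x)m(z)-1\in\Mat_2(R\otimes\CO(-N)).
\end{equation}
By Lemma \ref{classes}, the poles of any such $\gamma$ are bounded by a single
effective divisor $D_1$ of degree at most $2e+O(1)$. So we may let $\gamma$
range over the finite-dimensional space of matrices with poles bounded by $D_1$.
All the expressions in \eqref{model} then have poles bounded by a divisor of
degree at most $4e+O(1)$. Thus \eqref{model} is a system of equations of degree
at most $2$ over $\BF$ in the coordinates of $(x,\gamma)$. Add variables
$\lambda,\lambda'$ and the equation $\lambda\lambda'=1$. The total number of
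variables and equations is at most $c_1de+O(\nu)$, where $c_1$ is absolute
because $n^2\le2d$. The function $f_a$ has degree $2$.

This description is compatible with all finite extensions of $\BF$. Hence the
$L$-function of the sum $W_a$ can be computed either from \eqref{model} or from
$U_b\times\Gm$. By the first description and Theorem \ref{katz}, it has at most
$C_0^{c_1de+O(\nu)}$ zeros and poles, counted with multiplicity. By the second
description, Proposition \ref{vanishing} and Theorem \ref{deligne}, their
reciprocals have absolute value at most $q^{i_0/2}$. The required bound for
$W_a$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $V_x$ lies in the class $b$, there are exactly $|\Gamma_b|$ isomorphisms
$\iota$ over $\BF$. So \eqref{finite} becomes
$$
\varphi_T(m(z))=\frac1{|E|}\sum_{b\in\CS}\frac{\varphi(b)W(b)}{|\Gamma_b|}.
$$
By the Cauchy--Schwarz inequality, \eqref{norm} and Proposition \ref{sum},
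$$
|\varphi_T(m(z))|^2\le q^{-de+O(\nu)}\,C_1^{2de}\,\|\varphi\|_2^2
\sum_{b\in\CS}\frac{q^{\alpha_b}}{|\Gamma_b|}.
$$
A smooth connected affine group of dimension $\alpha$ over $\BF$ has at least
$(q-1)^\alpha$ rational points, as one sees from its unipotent radical and the
big cell of its reductive quotient. Applying this to the reduced identity
component of the automorphism group of $b$, we get
$q^{\alpha_b}/|\Gamma_b|\le(3/2)^{\alpha_b}$. By Lemma \ref{classes}, the last
sum is at most $(e+1)^n(3/2)^{2de}q^{O(\nu)}$. Since $(e+1)^n\le2^{de}$, there
is an absolute constant $c$ with
$$
|\varphi_T(m(z))|^2\le q^{O(\nu)}\,q^{-de}\exp(cde)\,\|\varphi\|_2^2 .
$$
As $|z|=q^{-e}$, this is the assertion of the theorem.
\end{proof}

\section{Large Fourier Coefficients}

In this section we prove Theorem \ref{sharp}. As in the classical
counterexamples, the large coefficients come from a theta series. Let
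$F=\BF(t)$, $n=2l$, $q>n$, $N=0$ and $\kappa=[\BF':\BF]$. For $e\ge1$, let $z_e$
be the idele that equals $t^{-e}$ at $\infty$ and $1$ elsewhere, and put
$$
Q=\begin{pmatrix}0&1_l\\1_l&0\end{pmatrix},\qquad T_e=t^{e-1}Q\,dt .
$$

\subsection{A theta function}
For a class $b$ with underlying vector bundle $V$ on $\BP^1_{\BF'}$, put
$$
\theta(b)=\bigl|H^0(V(-\infty))\bigr|^{\,l}.
$$

\begin{lem}\label{thetanorm}
For every $b$ one has $\theta(b)^2\le|\Gamma_b|$.
\end{lem}

\begin{proof}
Write $V$ as a direct sum of line bundles. Let $V^+$ be the sum of those of
positive degree, and let $\mu=\deg V^+$. Then $\theta(b)^2=q^{n\kappa\mu}$. The
subbundle $V^+$ is totally isotropic, for reasons of degree. The quotient
$(V^+)^\perp/V^+$ is a trivial bundle of even rank with a constant nondegenerate
form, so it has a constant Lagrangian subbundle. The preimage of the latter is a
Lagrangian subbundle $V_1\subset V$ of degree $\mu$.

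The automorphisms of $b$ that act trivially on $V_1$ and $V/V_1$ correspond to
the symmetric, respectively Hermitian, global sections of
$V_1\otimes\ol{V_1}$. By Riemann--Roch, these form an $\BF$-vector space of
dimension at least $(n+1)\mu$, respectively $2n\mu$. In both cases this is at
least $n\kappa\mu$.
\end{proof}

Let $P_e$ be the space of polynomials in $\BF'[t]$ of degree less than $e$.

\begin{lem}\label{thetacoef}
For every $T$,
$$
\theta_T(m(z_e))=q^{-\kappa lne}\cdot
\#\{\Xi\in\Mat_n(P_e)\mid\Xi Q\Xi^*dt=T\}.
$$
\end{lem}

\begin{proof}
By the long exact sequence, $H^0(V_x(-\infty))$ is the space of column vectors
$u\in P_e^n$ such that $xu$ vanishes in $H^1(L(-\infty))^n$. By Serre duality,
this is the radical of the symmetric or Hermitian form
$(u,v)\mapsto\sum\Res(v^*xu\,dt)$ on $P_e^n$. Hence
$$
|H^0(V_x(-\infty))|=q^{-\kappa ne}\sum_{u,v\in P_e^n}
\psi\bigl(\langle(uv^*+vu^*)dt,x\rangle\bigr).
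$$
Raise this to the $l$-th power, and let $\Xi$ be the matrix with columns
$u_1,\dots,u_l,v_1,\dots,v_l$. Then $\sum_i(u_iv_i^*+v_iu_i^*)=\Xi Q\Xi^*$, and
the lemma follows.
\end{proof}

\subsection{Counting similitudes}
Let $d'$ be the dimension over $\BF$ of the space of $A\in\Mat_l(\BF')$ with
$A^*=-A$. Thus $d'=\frac{l(l-1)}2$ in the symplectic case and $d'=l^2$ in the
unitary case. In both cases
\begin{equation}\label{rho}
\kappa ln-2d'=\rho_0 .
\end{equation}

\begin{lem}\label{count}
The equation $\Xi Q\Xi^*=t^{e-1}Q$ has at least $(q^{2d'}/2)^{e-1}$ solutions in
$\Mat_n(P_e)$.
\end{lem}

\begin{proof}
Equip the space of row vectors $(\BF')^n$ with the form $uQv^*$. Call $(I,I')$ a
{\sl polarization} if $I$ and $I'$ are complementary totally isotropic
subspaces. Let $\Pi$ be the projection onto $I$ along $I'$, acting on the right.
Then $\Pi Q\Pi^*=(1-\Pi)Q(1-\Pi)^*=0$. Hence $\Xi_\Pi=t\Pi+1-\Pi$ satisfies
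$\Xi_\Pi Q\Xi_\Pi^*=tQ$.

Fix a polarization $(I_0,I_0')$. Consider the sequences of polarizations
$(I_j,I'_j)$, $1\le j\le e-1$, such that
$$
I_j\cap I'_{j-1}=I'_j\cap I_{j-1}=0 .
$$
Each sequence gives a solution $\Xi=\Xi_{\Pi_1}\cdots\Xi_{\Pi_{e-1}}$. The
coefficient of $t^{e-1}$ in $\Xi$ is $\Pi_1\cdots\Pi_{e-1}$, whose kernel is
$I_1'$. The constant term is $(1-\Pi_1)\cdots(1-\Pi_{e-1})$, whose kernel is
$I_1$. So $\Xi$ determines $\Pi_1$, and by induction it determines the whole
sequence.

It remains to count the sequences. In a hyperbolic basis adapted to
$(I_{j-1},I'_{j-1})$, the next polarization is
$$
I_j=\{(u,uA)\},\qquad I'_j=\{(uA',u)\},
$$
where $A^*=-A$, $(A')^*=-A'$ and $\det(1-AA')\neq0$. For any pair $(A,A')$, the
polynomial $\det(1-\lambda AA')$ has at most $l$ roots $\lambda\in\BF^\times$.
So the number of choices at each step is at least
$q^{2d'}(1-\frac l{q-1})\ge q^{2d'}/2$.
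\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\theta^{(e)}$ be the function that equals $\theta$ on the classes of the
elements $u(x)m(z_e)$ and vanishes elsewhere. By Lemma \ref{classes}, applied
with any fixed auxiliary level, there are $O((e+1)^n)$ such classes. So Lemma
\ref{thetanorm} gives $\|\theta^{(e)}\|_2^2\ll(e+1)^n$. On the other hand, Lemmas
\ref{thetacoef} and \ref{count} and the identity \eqref{rho} give
$$
\theta^{(e)}_{T_e}(m(z_e))=\theta_{T_e}(m(z_e))\gg2^{-e}q^{-\rho_0e}.
$$
Therefore the continuous linear functional
$$
\varphi\longmapsto\varphi_{T_e}(m(z_e))\cdot|z_e|^{-\rho_0-\frac1{\log q}}
$$
on $L^2(0)$ has norm $\gg(e+1)^{-n/2}\,2^{-e}\exp(e)$, which tends to infinity
with $e$. By the uniform boundedness principle, these functionals are unbounded
on some $\varphi\in L^2(0)$.
\end{proof}

\end{document}
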